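# Central values of symmetric square L-functions of prime level, and the quadratic large sieve without ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distribution of $L(\frac12,\mathrm{sym}^2f)$ over newforms of prime level $q$ and trivial nebentypus. For almost all $q$ we prove unconditionally an asymptotic formula for the second moment, non-vanishing for a positive proportion of the forms, and upper and lower bounds towards the Keating–Snaith central limit conjecture. The main new tool is the removal of the $\varepsilon$ from Heath-Brown's quadratic large sieve.

## 1. Results

Fix an even integer $k\ge4$. For a prime $q$, let $f$ run over the normalized newforms of weight $k$ on $\Gamma_0(q)$, and put
$$L(s,\mathrm{sym}^2f)=(1-q^{-2s})\zeta(2s)\sum_n\lambda_f(n^2)n^{-s},\qquad L_f=L(\tfrac12,\mathrm{sym}^2f).$$
We write $\mathbb E_q$ and $\mathbb P_q$ for the average and the measure with weights $\omega_f=\Gamma(k-1)(4\pi)^{1-k}\langle f,f\rangle^{-1}$. The total mass is $1+O(1/q)$.

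**Previous results.** Lebacque, Matsumoto and Umegaki [LMU], and the same authors with Mine [LMMU], determined under GRH the limiting distribution of $\log L(\sigma,\mathrm{sym}^2f)$ for fixed $\sigma>1/2$. At the central point, the conjecture of Keating and Snaith [KS] predicts that
$$\mathcal V_f=\frac{\log|L_f|-\frac12\log\log q}{\sqrt{\log\log q}}$$
is asymptotically standard normal.

Much less is known there. Iwaniec and Michel [IM] proved $\mathbb E_qL_f^2\ll q^\varepsilon$, which with the first moment gives $L_f\neq0$ for a proportion $q^{-\varepsilon}$ of the forms. An asymptotic formula for the second moment has remained open (see [Liu]). Asymptotics and positive proportions are known in two other families:

- forms with real primitive nebentypus, where the conductor drops from $q^2$ to $q$ (Blomer [Bl]);
- forms of level one, averaged over the weight (Khan [Kh], Balkanova–Frolenkov [BF]).

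I know of no such result for the present family, even on average over $q$.

**Theorem 1.** *There is a set $\mathcal Q$ of primes, containing all but $O(x\exp(-(\log x)^{1/101}))$ of the primes up to $x$, such that the following hold as $q\to\infty$ in $\mathcal Q$.*

*(a) $\mathbb E_qL_f^2=\frac13(\log q)^3+O((\log q)^2)$.*

*(b) For all real $\alpha_1<\alpha_2$,*
$$\liminf\mathbb P_q\big(L_f>0,\ \alpha_1<\mathcal V_f<\alpha_2\big)>0.$$
*In particular, a positive proportion of the central values are non-zero.*

*(c) For every real $\alpha$,*
$$\limsup\mathbb P_q(\mathcal V_f\ge\alpha)\le\frac1{\sqrt{2\pi}}\int_\alpha^\infty e^{-x^2/2}\,dx.$$

Part (b) also holds for the unweighted proportion of forms. This follows from Cauchy–Schwarz and $\sum_f\omega_f^2\ll1/q$, which is Royer's bound for the second negative moment of $L(1,\mathrm{sym}^2f)$ [Ro].

Write $x\sim X$ for $X\le x<2X$, and $\sum^*$ for a sum over squarefree positive integers.

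**Theorem 2.** *For all $A,C\ge1$ and all complex numbers $\alpha_a$,*
$$\sum_{c\sim C}{}^{\!*}\ \Big|\sum_{a\sim A,\ a\text{ odd}}{}^{\!\!\!\!*}\ \alpha_a\Big(\frac ca\Big)\Big|^2\ll(A+C)\sum_a|\alpha_a|^2,$$
*with an absolute implied constant.*

This order of magnitude is optimal. Heath-Brown [HB] proved the bound with an extra factor $(AC)^\varepsilon$; see [dF] for the current state of the subject. Bounds without such a loss were known for special coefficients, notably in the work of X. Li [Li]. By dyadic decomposition, Theorem 2 gives the constant $O((M+N)\log(2\min(M,N)))$ for the full ranges $c\le M$, $a\le N$.

In the *Sato–Tate model*, $\lambda$ is multiplicative with $\lambda(p^j)=\sin((j+1)\theta_p)/\sin\theta_p$, where the $\theta_p$ are independent Sato–Tate angles. We write $\mathbb E$ for expectation in this model. The variables $\lambda(n)$ are orthonormal.

**Theorem 3.** *Let $q\to\infty$ through all primes.*

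*(a) $\mathbb E_qL_f^2\ll(\log q)^{11}$.*

*(b) For fixed $\sigma>1/2$, $L(\sigma,\mathrm{sym}^2f)$ converges in law to the corresponding random Euler product, which is almost surely positive.*

Part (b) removes GRH from the symmetric square limit theorem of [LMU, LMMU] for prime level. It is a short deduction from [IM]. I do not prove Theorem 1 for every prime or for weight 2.

**Method and credits.** As in [SY, Li], we bound the end of the approximate functional equation separately. This step tolerates only a small power of $\log q$, and that is why Theorem 2 is needed. The rest of the sum is cut into pieces, and longer pieces receive shorter mollifiers. That device is used for high derivatives of quadratic twists in [OA]. The truncated exponentials follow [RS], and the use of a mollified moment as a weight in a central limit theorem follows [BELP].

**Notation.** For $n\ne0$, $\mathrm{sq}(n)$ is the largest integer whose square divides $n$. We write $\tau$ for the divisor function and $(\frac ad)$ for the Kronecker symbol. The letters $p,q$ denote primes. From §3 on, constants may depend on $k$.

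## 2. The quadratic large sieve

### Proof of Theorem 2

Let $\eta>0$ be a small absolute constant. Splitting the sum into $O(1)$ parts, we may assume that $a$ runs over a set $\mathcal A$ of odd squarefree integers in $[A,Ae^{2\eta}]$, all congruent modulo 4.

**Step 1: positive kernels.** For $a,b\in\mathcal A$ let $g=(a,b)$ and $r=ab/g^2\equiv1\pmod 4$. Consider Zagier's series [Za]
$$Z_{a,b}(w)=L\Big(w,\Big(\frac{\cdot}{r}\Big)\Big)\prod_{p\mid g}\Big(1-\Big(\frac pr\Big)p^{-w}+p^{1-2w}\Big).$$
The character $(\frac\cdot r)$ is even, real and primitive. Hence
$$\Lambda_{a,b}(w)=(ab/\pi)^{w/2}\Gamma(w/2)Z_{a,b}(w)$$
is invariant under $w\mapsto1-w$. It is entire if $a\ne b$. If $a=b$, its only poles are simple ones at $1$ and $0$, with residues $a$ and $-a$.

Define $K_c(a,b)$ by
$$Z_{a,b}(w)=\frac{\zeta(2w)}{\zeta(2w+1)}\sum_{c\ge1}K_c(a,b)c^{-w}.$$
We claim that every matrix $K_c$ is positive semidefinite.

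Fix $p$, and define functions on $\mathcal A$ by
$$e_0(a)=1_{p\nmid a},\qquad e_1(a)=1_{p\mid a},\qquad \chi_0(a)=\Big(\frac pa\Big),\qquad\chi_1(a)=e_1(a)\Big(\frac p{a/p}\Big).$$
Write $[\phi]$ for the matrix $\phi(a)\phi(b)$, and put $X=p^{-w}$. Check separately the cases in which $p$ divides neither, one, or both of $a,b$. In each case, $1-X^2$ times the Euler factor of $Z_{a,b}$ equals
$$1+[\chi_0]X+\big([e_0]+p[e_1]-1\big)X^2+p[\chi_1]X^3.$$
Dividing by $1-X^2/p$ gives
$$K_p=[\chi_0],\qquad K_{p^2}=[e_0]+p[e_1]-\Big(1-\frac1p\Big)[e_0+e_1],\qquad K_{p^3}=p[\chi_1]+\frac{[\chi_0]}p,$$
and $K_{p^{j+2}}=K_{p^j}/p$ for $j\ge2$.

The matrix $K_{p^2}$ is positive semidefinite because $|x+y|^2\le(1+1/p)(|x|^2+p|y|^2)$. The others visibly are. Since $K_c$ is an entrywise product of these matrices, Schur's product theorem proves the claim. We also see that $K_c(a,b)=O_{a,b}(1)$, and that
$$K_c(a,b)=\Big(\frac ca\Big)\Big(\frac cb\Big)\quad\text{for squarefree }c.\tag{1}$$

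**Step 2: an exact identity.** For real $v$, the function
$$\Phi_v(w)=(2w-1)e^{(w-1/2)^2}\cosh\big(v(w-\tfrac12)\big)$$
is odd under $w\mapsto1-w$. Moving the contour to $\Re w=-1$ and using the functional equation gives
$$\frac1{2\pi i}\int_{(2)}\Lambda_{a,b}(w)\Phi_v(w)\,dw=1_{a=b}\,a\,e^{1/4}\cosh(v/2).\tag{2}$$
Put
$$G(w)=(2w-1)e^{(w-1/2)^2}\pi^{-w/2}\frac{\Gamma(w/2)\zeta(2w)}{\zeta(2w+1)},\qquad \kappa(u)=\frac1{2\pi i}\int_{(2)}G(w)e^{-u(w-1/2)}\,dw.$$
The function $G$ is holomorphic in a neighbourhood of $\Re w\ge0$. It is **strictly positive on $[0,1]$**, since both $(2w-1)\zeta(2w)$ and $\Gamma(w/2)/\zeta(2w+1)$ are.

By the classical bounds for $\zeta$ on the 1-line, $G(it)$ is a Schwartz function. The function $\kappa$ is real. Using the line $\Re w=0$ for $u<0$, and then Laplace inversion, we obtain
$$\kappa^{(j)}(u)\ll_j\frac{e^{-|u|/2}}{(1+|u|)^4},\qquad\int\kappa(v)e^{\theta v}\,dv=G(\tfrac12+\theta)\quad(|\theta|\le\tfrac12).\tag{3}$$

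Let $u_0=\log(C/A)$ and $T\ge1$, and define the even function
$$W(u)=\exp\Big(-\tfrac12\sqrt{T^2+u^2}\Big)\sum_\pm\frac1{T^2+(u\pm u_0)^2}.$$
With $\theta(u)=u/(2\sqrt{T^2+u^2})$, we have
$$\frac{W(u-v)}{W(u)}\le e^{|v|/2}(1+|v|)^2,\qquad \frac{W(u-v)}{W(u)}=\exp\Big(\theta(u)v+O\Big(\frac{|v|+v^2}T\Big)\Big).$$
So (3) and dominated convergence give
$$(\kappa*W)(u)=\big(G(\tfrac12+\theta(u))+o(1)\big)W(u)\qquad(T\to\infty),$$
uniformly in $u$ and $u_0$. Fix a large absolute constant $T$. Then $F(u)=e^{-u/2}(\kappa*W)(u)$ satisfies
$$F(u)\asymp e^{-u/2}W(u)>0,\qquad F^{(j)}(u-t)\ll F(u)\quad(j\le2,\ |t|\le1).\tag{4}$$

Insert the Dirichlet series into (2) and integrate against $W(v)\,dv$. All sums and integrals converge absolutely, and we get
$$\sum_{c\ge1}K_c(a,b)F\Big(\log\frac c{\sqrt{ab}}\Big)=1_{a=b}\,a\,e^{1/4}\int W(v)\cosh(v/2)\,dv.\tag{5}$$
The last integral is $O(1)$, uniformly in $u_0$.

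**Step 3: freezing the weight.** Put $u_c=\log(c/A)$ and $s_a=\frac12\log(a/A)\in[0,\eta]$. Regard $K_c$ as a Hermitian form, and let
$$\mathcal B=\max_{\|\alpha\|\le1}\sum_cF(u_c)K_c(\alpha,\alpha)<\infty.$$
The weight in (5) is
$$F(u_c-s_a-s_b)=F(u_c)-\int_0^\eta F'(u_c-t)(1_{t<s_a}+1_{t<s_b})\,dt+\int_0^\eta\!\!\int_0^\eta F''(u_c-t-t')1_{t<s_a}1_{t'<s_b}\,dt\,dt'.$$
Take an extremal $\alpha$, multiply (5) by $\alpha_a\overline{\alpha_b}$, and sum over $a,b$. The vectors $(\alpha_a1_{t<s_a})_a$ have norm at most 1. By (4) and Cauchy–Schwarz for the positive forms $K_c$, the integrals contribute $O(\eta\mathcal B)$. Thus $\mathcal B\le O(A)+O(\eta\mathcal B)$, and $\mathcal B\ll A$ once $\eta$ is small.

Finally, $F(u_c)\gg\min(1,A/C)$ for $c\sim C$. Discard all terms except the squarefree $c\sim C$, and use (1). ∎

**Corollary 4.**

*(a) If $|\alpha_a|\le1$ and $\alpha$ is supported on $0<|a|\le A$, $\mathrm{sq}(a)\le Y$, then*
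$$\sum_{d\sim C}{}^{\!*}\ \Big|\sum_a\alpha_a\Big(\frac ad\Big)\Big|^2\ll(A+C)A\log^2(2Y).$$

*(b) For all complex $\delta_\Delta$,*
$$\sum_{q\sim Q}\Big|\sum_{0<|\Delta|\le X}\delta_\Delta\Big(\frac\Delta q\Big)\Big|^2\ll(X+Q\sqrt X)\sum|\delta_\Delta|^2.$$

*(c) For $\frac12\le\Re s\le\frac34$, with $\Delta_0$ running over fundamental discriminants and $1$,*
$$\sum_{|\Delta_0|\le X}|L(s,\chi_{\Delta_0})|^4\ll X\big((1+|s|)\log 3X\big)^{O(1)}.$$

*Proof.* Write the inner variable as $\epsilon a_0n^2$, with $\epsilon\in\{\pm1,\pm2\}$ and $a_0$ positive, odd and squarefree. Fix $\epsilon$, $n$, the class of $a_0$ modulo 4, and a dyadic range $a_0\sim A'$. By quadratic reciprocity, Theorem 2 applies to each such piece.

For (a), use Minkowski's inequality and $\sum_{n\le Y}\sum_{A'\le A/n^2}\sqrt{A'}\ll\sqrt A\log2Y$. For (b), use Minkowski, Cauchy–Schwarz and $\sum_n\sum_{A'\le X/n^2}(A'+Q)\ll X+Q\sqrt X$.

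The argument for (a) also gives
$$\sum_{|\Delta_0|\sim X}\Big|\sum_{n\sim N}\gamma_n\chi_{\Delta_0}(n)\Big|^2\ll(X+N)(\log3N)^{O(1)}\quad\text{if }|\gamma_n|\le\tau(n)/\sqrt n.$$
Part (c) follows from the approximate functional equation for $L(s,\chi_{\Delta_0})^2$ [IK, Theorem 5.3]. Its weights decay rapidly beyond $N\asymp X(1+|s|)$, and Mellin inversion separates $n$ from $\Delta_0$ in them. ∎

## 3. Second moments of Dirichlet polynomials

Let $Q$ be a large power of 2, let $q\sim Q$, and put $\mathcal L=\log Q$. For a function $x$ on the positive integers, write
$$D(x)=\sum_n x(n)\lambda_f(n^2)n^{-1/2}.$$
We use the same notation in the Sato–Tate model. The norm $\|\cdot\|$ is that of $L^2(\mathbb P_q)$.

Petersson's formula reads
$$\mathbb E_q\lambda_f(m)\lambda_f(n)+\mathrm{Old}_q(m,n)=1_{m=n}+2\pi i^{-k}\sum_{q\mid c}\frac{S(m,n;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).$$
The oldform term is a positive semidefinite kernel, and it is $O(\tau(m)\tau(n)/q)$ if $q\nmid mn$ [ILS, §2]. Trivial estimates give
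$$\mathbb E_q\lambda_f(m^2)\lambda_f(n^2)=1_{m=n}+O((mn)^3/q).\tag{6}$$

For long polynomials we must estimate
$$\mathcal K_q(x,U)=\sum_{m,n}\frac{x(m)U(n)}{\sqrt{mn}}\sum_{q\mid c}\frac{S(m^2,n^2;c)}cJ_{k-1}\Big(\frac{4\pi mn}c\Big).$$
Fix a smooth $W_0$ with $1_{[1,4]}\le W_0\le1_{[1/2,8]}$, and put $U_{N,t}(y)=W_0(y/N)(y/N)^{it}$.

**Proposition 5.** *Let $U=U_{N,t}$ with $\frac14\le N\le Q^2$. Write $\mathcal T$ for a fixed large power of $\mathcal L(1+|t|)$.*

*(i) If $|x(m)|\le1$, $x$ is supported on $m\le X$, and $N\le X\le Q$, then*
$$\sum_{q\sim Q}|\mathcal K_q(x,U)|\ll(QX)^{1/2}\,\mathcal T.$$

*(ii) If $Y\ge2$, then*
$$\mathcal K_q(\overline U,U)\ll(1+|t|)^{O(1)}(1+N/Q)^2(\log Y)^7+R_q,$$
*where $R_q\geq0$ and $\sum_{q\sim Q}R_q\ll(Q+N)Y^{-1/8}\,\mathcal T$.*

*Proof.* We treat both parts together. In (i) put $Y=\frac12$. In (ii) put $x=\overline U$ and $X=8N$.

**Step 1: Poisson summation.** Open the Kloosterman sum, with summation variable $u$, and substitute $y\mapsto\bar uy$. With $\Delta=b^2-4m^2$, this gives
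$$\sum_{y\bmod c}S(m^2,y^2;c)e\Big(\frac{by}c\Big)=\sum_{y\bmod c}\ \sum_{(u,c)=1}e\Big(\frac{\bar u(y^2+by+m^2)}c\Big)=c\,g_c(\Delta),$$
where
$$g_c(\Delta)=\sum_{d\mid c}\mu(c/d)\,\#\{z\bmod2d:\ z^2\equiv\Delta\bmod4d\}.$$
Poisson summation in $n$ therefore gives
$$\mathcal K_q(x,U)=\sum_m\frac{x(m)}{\sqrt m}\sum_{b\in\mathbb Z}\sum_{q\mid c}g_c(\Delta)I(m,b,c),$$
$$I(m,b,c)=\frac1c\int\frac{U(y)}{\sqrt y}J_{k-1}\Big(\frac{4\pi my}c\Big)\cos\Big(\frac{2\pi by}c\Big)dy.$$
The sum converges absolutely, since $g_c(\Delta)\ll c^{1/2+\varepsilon}$ and $I\ll_{m,U}c^{-k}(1+|b|/c)^{-2}$.

The coefficient $g_c(0)$ is $\varphi(c)/\sqrt c$ if $c$ is a square and 0 otherwise. So the terms with $\Delta=0$ contribute
$$\ll\sum_{j\geq1}\frac X{qj}\min\Big(1,\frac{X^2}{q^2j^2}\Big)\ll\frac Xq\log\Big(2+\frac Xq\Big),$$
which is acceptable in both parts.

For $\Delta\ne0$, write $\Delta=\Delta_0F^2$ with $\Delta_0$ fundamental or 1. By [Za, Proposition 3],
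$$\sum_c\frac{g_c(\Delta)}{c^s}=\frac{L(s,\chi_{\Delta_0})}{\zeta(2s)}\sum_{d\mid F}\frac{\mu(d)\chi_{\Delta_0}(d)}{d^s}\sum_{h\mid F/d}h^{1-2s}.$$
Taking the sum over $h$ outside and comparing Euler products, we rewrite this as
$$\sum_c\frac{g_c(\Delta)}{c^s}=\sum_{(r,h)}\frac{\mu(r)h}{(rh)^{2s}}\ \sum_d{}^{\!*}\Big(\frac{\Delta/h^2}d\Big)d^{-s}.\tag{7}$$
Here $(r,h)$ runs over the pairs with $rh^2\mid\Delta$ and $\Delta/h^2\equiv0,1\pmod4$, and $c=dr^2h^2$. The inner sum equals
$$\frac{L(s,\chi_{\Delta_0})}{\zeta(2s)}\prod_{p\mid\Delta/h^2}\frac{1-\chi_{\Delta_0}(p)p^{-s}}{1-p^{-2s}}.\tag{8}$$

Factor $\Delta=aa'$, with $a=b-2m$ and $a'=b+2m$. Call a term with $q\nmid\Delta$ a *head term* if
$$\max(r,h,\mathrm{sq}(a),\mathrm{sq}(a'))\le Y.\tag{9}$$
In (i) there are no head terms.

**Step 2: the other terms.** Let $G_{m,b}(s)$ be the part of (7) in which (9) fails. It does not depend on $q$. The non-head terms with $q\mid c$ have the following generating series $P(s)$.

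- If $q\nmid\Delta$, then $P(s)=(\frac\Delta q)q^{-s}\big(1+(\frac\Delta q)q^{-s}\big)^{-1}G_{m,b}(s)$.
- If $q\mid\Delta$, then $P(s)$ is the part of (7) with $q\mid rh$.

By Mellin inversion, their contribution to the sum over $c$ is
$$\frac1{2\pi i}\int_{(3/2)}\widetilde U(s-\tfrac12)\Psi_s(m,b)P(s)\,ds,\qquad\Psi_s(m,b)=\int_0^\infty J_{k-1}(4\pi my)\cos(2\pi by)\,y^{-s}dy.$$

Move the contour to $\Re s=\frac12+1/\mathcal L$. The series $P$ can have a pole at $s=1$ only if $\Delta$ is a positive square. In that case $|b|>2m$, and $\Psi_1(m,b)=0$ because the Weber–Schafheitlin formula [GR, 6.693.2] contains the factor $\cos((k-1)\pi/2)$. So there is no residue.

On the new line, $\widetilde U(s-\frac12)\ll_j(1+|\Im s+t|)^{-j}$ for every $j$. Rescaling $y$ and integrating by parts three times, which is allowed because $k\ge4$, gives
$$\Psi_s(m,b)\ll\mathcal L|s|^3m^{-1/2}(1+|b|/m)^{-3}.$$
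Put $\mathcal G(\Delta)=\mathcal L\,\tau(\Delta)^4|L(s,\chi_{\Delta_0})|$. By (8),
$$G_{m,b}(s)\ll\mathcal G_Y(\Delta):=\mathcal G(\Delta)\big(Y^{-1}+1_{\mathrm{sq}(\Delta)>Y}\big),$$
and hence
$$P(s)=\Big(\frac\Delta q\Big)q^{-s}G_{m,b}(s)+O\Big(\frac{\mathcal G_Y(\Delta)}q\Big)+O\Big(\mathcal G(\Delta)\Big(\frac{1_{q\mid\Delta}}q+1_{q^2\mid\Delta}\Big)\Big).\tag{10}$$

Restrict to $m\sim M$ and $m+|b|\sim B\ge M$. Then $|\Delta|\ll B^2$, and each $\Delta$ comes from at most $2\tau(\Delta)$ pairs $(m,b)$. Let $\preccurlyeq$ suppress fixed powers of $(1+|s|)\mathcal L\log3B$. Each pair has weight $m^{-1/2}|\Psi_s|\preccurlyeq M^2/B^3$.

There are $O(B^2/Y)$ values of $\Delta$ with $\mathrm{sq}(\Delta)>Y$, and $\mathcal G(q^2\Delta)\ll\mathcal G(\Delta)$. So Corollary 4(c) and Hölder's inequality give
$$\sum_\Delta\tau(\Delta)^2\mathcal G_Y(\Delta)^2\preccurlyeq B^2Y^{-1/4},\qquad\sum_\Delta\tau(\Delta)\mathcal G(\Delta)\Big(\frac{1_{q\mid\Delta}}q+1_{q^2\mid\Delta}\Big)\preccurlyeq B^2q^{-3/2}.$$

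The first term of (10) contributes $q^{-s}\sum_\Delta\delta_\Delta(\frac\Delta q)$, where $\delta_\Delta$ is independent of $q$ and $\sum|\delta_\Delta|^2\preccurlyeq(M/B)^4Y^{-1/4}$. By Cauchy–Schwarz and Corollary 4(b), the sum of its absolute values over $q\sim Q$ is
$$\preccurlyeq(B^2+QB)^{1/2}\frac{M^2}{B^2}Y^{-1/8}\le\big(M+\sqrt{QM}\big)\frac MB\,Y^{-1/8}.$$
The second term of (10), summed trivially over $q$, obeys the same bound. The third contributes $\preccurlyeq(M^2/B)q^{-3/2}$ for each $q$.

Summing over dyadic $B$ and $M\le X$, and integrating over $s$, proves (i). In (ii), the first two contributions make up $R_q$, and the third is absorbed in the first term of the bound.

**Step 3: the head terms.** These contribute
$$\sum_{a\equiv a'\ (4)}\Big(\frac{aa'}q\Big)\sum_{(r,h)}\mu(r)h\sum_{q\nmid d}{}^{\!*}\Big(\frac{aa'/h^2}d\Big)\,w(m,b,qdr^2h^2),$$
subject to (9), where $w(m,b,c)=\overline U(m)m^{-1/2}I(m,b,c)$. We bound this for each individual $q$, suppressing powers of $1+|t|$. Localize smoothly to $c\asymp C$.

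- If $C\ge N^2$, put $w_C=C^{-1}(N^2/C)^3$ and $A=A'=C/N$. The power series of $J_{k-1}$ shows that $w/w_C$ is a Schwartz function of $(m/N,\ bN/C,\ c/C)$, with bounded seminorms.
- If $C<N^2$, put $w_C=C^{-1/2}N^{-1}$. Write $J_{k-1}(4\pi z)=z^{-1/2}\sum_\pm e(\pm2z)j_\pm(z)$, where $z^nj_\pm^{(n)}(z)\ll_n1$ for $z\gg1$. Then $w/w_C$ is a sum of two such Schwartz functions, of $(m/N,\ aN/C,\ c/C)$ and of $(m/N,\ a'N/C,\ c/C)$. Put $(A,A')=(C/N,N)$ for the first and $(N,C/N)$ for the second.

In all cases $m\asymp N$, and
$$A,A'\ge C/N,\qquad w_CAA'=\min\big((N^2/C)^2,(C/N^2)^{1/2}\big).\tag{11}$$

Decompose the middle variable smoothly into ranges of size $R=1,2,4,\dots$. The $R$th piece is supported on $|a|\ll RA$, $|a'|\ll RA'$. Its Fourier transform has $L^1$ norm $O(R^{-4})$, so Fourier inversion separates $a$, $a'$ and $d$ at that cost.

Fix $r$, $h$ and $n_1=(a,rh^2)$, and put $n_2=rh^2/n_1$. The condition $rh^2\mid aa'$ becomes $n_2\mid a'$. Write $a=n_1a_1$ and $a'=n_2a_2$. Then
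$$\Big(\frac{aa'/h^2}d\Big)=\Big(\frac rd\Big)\Big(\frac{a_1}d\Big)\Big(\frac{a_2}d\Big).$$
Fixing $a_1$ and $a_2$ modulo 4 removes the remaining joint conditions. By (11),
$$d\asymp\frac C{qr^2h^2}\ll\frac NQ\min\Big(\frac A{n_1},\frac{A'}{n_2}\Big).$$
Cauchy–Schwarz in $d$ and Corollary 4(a) therefore bound the sum over $a_1,a_2,d$ by
$$O\Big((1+N/Q)\frac{R^2AA'}{rh^2}\log^2Y\Big).$$
Multiply by $hw_CR^{-4}$ and sum. The sums over $R$ and $C$ converge, by (11), and
$$\sum_{r,h\le Y}\frac{\tau(rh^2)}{rh}\ll\log^5Y.$$
So the head terms contribute $O((1+N/Q)\log^7Y)$. ∎

Put $H_*=\mathcal L^{1/100}$. A *bump* is a smooth function supported in $[1,4]$ whose $j$th derivative is $O_j(1)$. A smooth function $U$ is *admissible* if $y^jU^{(j)}(y)\ll_j\mathcal L$ for $y\ge\frac14$ and $j\geq0$. Below, $N$ runs over powers of 2 in $[\frac14,Q^2]$.

**Proposition 6.** *For every prime $q\sim Q$ and every bump $W$,*
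$$\|D(W(\cdot/N))\|\ll(1+N/Q)\mathcal L^{7/2}.\tag{12}$$
*Moreover, all but $O(Qe^{-H_*/10})$ primes $q\sim Q$ are **good**, in the following sense.*

*(G1) The bound (12) holds with $H_*$ in place of $\mathcal L$.*

*(G2) If $H\ge H_*$, $\ell\le e^{H/100}$, and $U_1,U_2$ are admissible and vanish for $y\ge Qe^{-H}$, then*
$$\mathbb E_q\big[\lambda_f(\ell^2)D(U_1)D(U_2)\big]=\mathbb E\big[\lambda(\ell^2)D(U_1)D(U_2)\big]+O(e^{-H/10}).$$

*Proof.* Mellin inversion gives $W(y/N)=\int\widehat W(t)U_{N,t}(y)\,dt$ with $\widehat W$ rapidly decreasing. Positivity of the oldform term gives
$$\|D(U_{N,t})\|^2\ll1+|\mathcal K_q(\overline{U_{N,t}},U_{N,t})|.$$
Proposition 5(ii) with $Y=Q^{100}$ now proves (12).

Next take $Y=e^{H_*}$, and let $d\varpi(t)=(1+|t|)^{-B_0}dt$ with $B_0$ a large constant. By Markov's inequality,
$$\sum_N(1+N/Q)^{-1}\int R_q\,d\varpi(t)\le1$$
for all but $O(Qe^{-H_*/10})$ primes. These primes satisfy (G1).

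For (G2) it suffices to treat integers $H\ge H_*-1$ and $\ell\le2e^{H/100}$. Let $N_1,N_2\le Qe^{-H}$. In the ranges that occur, the Hecke relation
$$\lambda(\ell^2)\lambda(m^2)=\sum_{d\mid(\ell^2,m^2)}\lambda\big((\ell m/d)^2\big)$$
holds both for $f$ and in the model. It shows that $\lambda(\ell^2)D(U_{N_1,t_1})=D(x)$, where $x\ll\ell$ and $x$ is supported up to $8\ell Qe^{-H}<Q$.

By Petersson's formula and Proposition 5(i), the absolute error in (G2) for the weights $U_{N_1,t_1},U_{N_2,t_2}$, summed over $q$, is
$$\ll Q\ell^{3/2}e^{-H/2}\big(\mathcal L(1+|t_2|)\big)^{O(1)}.$$
Sum the absolute errors over $\ell,N_1,N_2$ and integrate against $d\varpi(t_1)\,d\varpi(t_2)$. The result is at most $e^{-H/5}$ for all but $O(Qe^{-H/4})$ primes. Discard these primes for every $H$. A dyadic partition of $U_1$ and $U_2$ then gives (G2). ∎

Finally we recall the approximate functional equation. Let
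$$\gamma(s)=\pi^{-3s/2}\Gamma(\tfrac{s+1}2)\Gamma(\tfrac{s+k-1}2)\Gamma(\tfrac{s+k}2).$$
The function $q^s\gamma(s)L(s,\mathrm{sym}^2f)$ is entire and invariant under $s\mapsto1-s$ (see [IM]). Hence
$$L_f=D(V_q)+O(1/q),\qquad V_q(y)=\frac2{2\pi i}\int_{(1)}\zeta(1+2s)\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\Big(\frac qy\Big)^s\frac{ds}s.\tag{13}$$
For $y\le q$ we have $V_q(y)=\log(q/y)+c_k+O(y/q)$, with $c_k$ a constant. For $y\ge q$, $V_q(y)$ decays faster than any power of $y/q$. Both statements may be differentiated with respect to $\log y$.

## 4. Proof of Theorem 1

Let $\mathcal Q$ be the set of good primes, over all $Q$, and let $q\in\mathcal Q$. Let $j_0$ be a large integer. Implied constants in this section do not depend on $j_0$, and $o(1)$ refers to $Q\to\infty$ with $j_0$ fixed.

### 4.1. Decomposition and part (a)

Put
$$z_j=Q^{2^{-j}},\qquad H_j=j^32^{-j}\mathcal L,$$
and let $j_1$ be the largest $j$ with $H_j\ge H_*$. Fix a smooth $\psi$ with $1_{[2,\infty)}\le\psi\le1_{[1,\infty)}$, and write $\psi_h(y)=\psi(\log(Q/y)/h)$. Define
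$$T_{j_0}=D(V_q\psi_{H_{j_0}}),\qquad T_j=D\big(V_q(\psi_{H_j}-\psi_{H_{j-1}})\big)\quad(j_0<j\le j_1),\qquad T_\infty=L_f-\sum_{j=j_0}^{j_1}T_j.$$

Up to a negligible error, $T_\infty$ consists of dyadic pieces with $Qe^{-4H_*}\ll N\le Q^2$ and weights $O(H_*(1+N/Q)^{-2})$. So (G1) gives
$$\|T_\infty\|\ll H_*^{11/2}\le\mathcal L^{1/10}.\tag{14}$$
By (G2) with $\ell=1$,
$$\|L_f-T_\infty\|^2=\sum_n\frac{V_q(n)^2\psi_{H_{j_1}}(n)^2}n+o(1)=\frac{\mathcal L^3}3+O(\mathcal L^2).$$
Together with (14), this proves part (a).

### 4.2. Mollifiers

For $\nu,j\ge j_0$ put
$$X_\nu=\sum_{z_{\nu+1}<p\le z_\nu}\frac{\lambda_f(p^2)}{\sqrt p},\qquad S_j=\sum_{\nu\ge j}X_\nu,\qquad E_\nu(x)=\sum_{n\le20\nu^2}\frac{x^n}{n!}.$$
A *mollifier at scale $j$* is a product
$$M=\prod_{\nu\ge j}E_\nu(\beta_\nu X_\nu),\qquad\beta_\nu\in\mathbb C,\quad|\beta_\nu|\le2.$$
Let $\Omega$ be the event that $|X_\nu|\le\nu^2$ for all $\nu\ge j_0$. Taylor's theorem gives
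$$M=\big(1+O(e^{-j^2})\big)\exp\Big(\sum_{\nu\geq j}\beta_\nu X_\nu\Big)\quad\text{on }\Omega.\tag{15}$$

By the Hecke relations, $X_\nu^n$ is a combination of the $\lambda(\ell^2)$ with $\ell\le z_\nu^n$. Its coefficients are non-negative, and setting all $\theta_p=0$ shows that their sum is at most $z_\nu^{4n}$.

Consequently, for each of $M$, $|M|^2$ and $X_j^{2j^2}$, the largest $\ell$ and the sum of the absolute values of the coefficients are both at most
$$\exp\big(O(j^22^{-j}\mathcal L)\big)\le e^{H_j/100}\le Q^{1/10}.$$
We may therefore replace $\mathbb E_q$ by $\mathbb E$, with error $O(e^{-H_*/20})$, in the following cases: for $|M|^2$ and $X_j^{2j^2}$, by (6); and for $|T_jM|^2$ and $T_jM$ with $j\le j_1$, by (G2).

In the model, $\mathbb E|X_\nu|^n\le O(n)^{n/2}$ by Hoeffding's inequality, since $\sum1/p\ll1$ on each block. This has two consequences. First, Markov's inequality with $n=2\nu^2$ gives
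$$\mathbb P_q(\Omega^c)\ll e^{-j_0^2}+o(1).\tag{16}$$
Second, for $|\beta|\le2$,
$$\big(\mathbb E|E_\nu(\beta X_\nu)-e^{\beta X_\nu}|^4\big)^{1/4}\ll e^{-\nu^2}.\tag{17}$$

**Lemma 7.** *Let $M$ be a mollifier at scale $j$, where $j_0\le j\le j_1$. Put $\gamma_p=\Re\beta_\nu$ for $p$ in the $\nu$th block. Put $h_{j_0}=\mathcal L$, and $h_j=H_j$ for $j>j_0$. Then*
$$\mathbb E_q|M|^2\ll\exp\Big(\sum_{p\le z_j}\frac{2\gamma_p^2}p\Big),\qquad\mathbb E_q|T_jM|^2\ll\frac{h_j^3}{\log^2z_j}\exp\Big(\sum_{p\le z_j}\frac{2(\gamma_p+1)^2}p\Big).$$

*Proof.* We may work in the model. The first bound follows from independence and (17).

For the second, consider a weight $U(y)=h\,W(\log(Q/y)/h)$, where $W$ is a bump and $h\ge H_j$. For $j>j_0$, the weight of $T_j$ has this form with $h=H_j$. The weight of $T_{j_0}$ is, on $y\geq1$, a sum of such weights over $h=2^nH_{j_0}\le\mathcal L$. So it suffices to prove the bound for $D(U)$, with $h$ in place of $h_j$.

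Fourier inversion of $e^xW(x)$ gives
$$U(y)=h\int\vartheta(t)(Q/y)^w\,dt,\qquad w=\frac{-1+it}h,$$
with $\vartheta$ rapidly decreasing. Put
$$P_p(w)=\sum_{n\ge0}\lambda(p^{2n})p^{-n(1/2+w)},\qquad P(w)=\prod_{p\le z_j}P_p(w).$$
Factor each integer as a $z_j$-smooth number times a number $r$ with no prime factor up to $z_j$. Orthonormality of the $\lambda(r^2)$ and Cauchy–Schwarz in $t$ give
$$\mathbb E|D(U)M|^2\ll h^2\sum_{r\le Q}\frac1r\Big(\frac rQ\Big)^{2/h}\int|\vartheta(t)|\,\mathbb E|P(w)M|^2\,dt.$$
By the upper bound sieve, the sum over $r$ is $O(h/\log z_j)$.

The last expectation factors over the blocks, and the part of $P(w)$ belonging to one block has bounded moments. By (17), replacing $E_\nu$ by the exponential changes the $\nu$th factor by $O(e^{-\nu^2})$. At a single prime,
$$\mathbb E\big|P_p(w)e^{\beta_\nu\lambda(p^2)/\sqrt p}\big|^2=1+\frac{|p^{-w}|^2+4\gamma_p\Re p^{-w}+2\gamma_p^2}p+O(p^{-3/2}).$$
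Since $h\ge\log z_j$, we have $|p^{-w}|\le e$ and $\sum_{p\le z_j}|p^{-w}-1|/p\ll\log(2+|t|)$. Hence
$$\mathbb E|P(w)M|^2\ll(2+|t|)^{O(1)}\exp\Big(\sum_{p\le z_j}\frac{2(\gamma_p+1)^2-1}p\Big).$$
Mertens' theorem completes the proof. ∎

Put $S=S_{j_0}$, $v=\log\mathcal L$, $\Xi=2^{j_0/2}\mathcal L^{1/2}$ and $N_j=T_je^{-S}/\Xi$. Then
$$L_f=\Xi\,e^S\,(N_{j_0}+N'+N_\infty),\qquad N'=\sum_{j_0<j\le j_1}N_j.\tag{18}$$

The variable $S/\sqrt v$ is asymptotically standard normal. Indeed, by (6), the primes up to $Q^{1/v}$ contribute asymptotically Gaussian moments, and the remaining primes contribute $O(\log v)$ to the mean square of $S$. So (14) shows that $N_\infty\to0$ in probability.

**Lemma 8.** *We have*
$$\mathbb E_q[N_{j_0}^21_\Omega]\ll2^{j_0},\qquad\mathbb E_q\big[(1+|N_{j_0}|)\,|N'|^{3/5}1_\Omega\big]\ll j_0^32^{-j_0/10}.$$

*Proof.* The first bound is Lemma 7 with all $\beta_\nu=-1$, together with (15).

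For $j>j_0$ write $N_j=R_jY_j$, where
$$R_j=2^{-(j-j_0)/2}e^{S_j-S},\qquad Y_j=2^{(j-j_0)/2}\,T_je^{-S_j}/\Xi.$$
Lemma 7 at scale $j$, with all $\beta_\nu=-1$, gives $\mathbb E_q[Y_j^21_\Omega]\ll j^92^{-2j_0}$.

Next apply Lemma 7 at scale $j_0$. In its first bound take $\beta_\nu=-\frac37\cdot1_{\nu<j}$, and in its second take $\beta_\nu=-1-\frac37\cdot1_{\nu<j}$. Since $\sum_{z_j<p\le z_{j_0}}1/p=(j-j_0)\log2+O(1)$, we get
$$\mathbb E_q[R_j^{6/7}1_\Omega]\ll2^{-3(j-j_0)/49},\qquad\mathbb E_q[N_{j_0}^2R_j^{6/7}1_\Omega]\ll2^{j_0}2^{-3(j-j_0)/49}.$$
Now apply Hölder's inequality to
$$(1+|N_{j_0}|)|N_j|^{3/5}=\big((1+|N_{j_0}|)^2R_j^{6/7}\big)^{1/2}\big(Y_j^2\big)^{3/10}\big(R_j^{6/7}\big)^{1/5}.$$
The expectation on $\Omega$ is $\ll j^32^{-j_0/10}2^{-3(j-j_0)/70}$. Sum over $j$, using $|N'|^{3/5}\le\sum|N_j|^{3/5}$. ∎

**Lemma 9.** *There is a quantity $\mathfrak m\asymp1$ such that, for every fixed $\phi\in C_c^\infty(\mathbb R)$,*
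$$\mathbb E_q\big[N_{j_0}\phi(S/\sqrt v)1_\Omega\big]=\frac{\mathfrak m}{\sqrt{2\pi}}\int\phi(x)e^{-x^2/2}dx+O_\phi(2^{-j_0})+o(1).$$

*Proof.* Fix $\xi\in\mathbb R$. Let $M=\sum_\ell x_\ell\lambda(\ell^2)$ be the mollifier at scale $j_0$ with every $\beta_\nu$ equal to $\beta=-1+i\xi/\sqrt v$. Lemma 7 gives $\|T_{j_0}M\|\ll2^{j_0/2}\Xi$. So (15), (16) and (G2) give
$$\mathbb E_q\big[N_{j_0}e^{i\xi S/\sqrt v}1_\Omega\big]=\Xi^{-1}\mathbb E[T_{j_0}M]+O(2^{-j_0})+o(1).$$
On the support of $x_\ell$, the weight of $T_{j_0}$ is $\log(q/\ell)+c_k+O(\ell/q)$. Hence
$$\mathbb E[T_{j_0}M]=(\log q+c_k)\mathcal M(0)+\mathcal M'(0)+o(1),\qquad\mathcal M(w)=\sum_\ell\frac{x_\ell}{\ell^{1/2+w}}=\mathbb E[P(w)M].$$

Let $|w|\le1/\log z_{j_0}$. As in Lemma 7, replace $E_\nu$ by the exponential in each block. The local factors are then
$$\mathbb E\big[P_p(w)e^{\beta\lambda(p^2)/\sqrt p}\big]=1+\frac{\beta p^{-w}+\beta^2/2}p+O(p^{-3/2}),$$
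with an error term analytic in $\beta$. They are positive at $w=0$, $\beta=-1$, because $P_p(0)>0$. Also $\beta+\beta^2/2=-\frac12-\xi^2/(2v)$. It follows that
$$\mathcal M(0)=\mathfrak m_0e^{-\xi^2/2}\big(1+O(e^{-j_0^2})+o(1)\big),\qquad\mathcal M(w)\ll\mathfrak m_0,$$
where $\mathfrak m_0\asymp(\log z_{j_0})^{-1/2}=\Xi/\mathcal L$ is independent of $\xi$. Cauchy's estimate gives $\mathcal M'(0)\ll2^{-j_0}\Xi$.

This proves the claim for $\phi(x)=e^{i\xi x}$, with $\mathfrak m=\mathfrak m_0\mathcal L/\Xi$ and with the constant in $O(2^{-j_0})$ independent of $\xi$. Fourier inversion and dominated convergence finish the proof. ∎

### 4.3. Parts (b) and (c)

By Lemma 8, the variable $(N_{j_0}+N'+N_\infty)1_\Omega$ is bounded in probability. So (18) and (16) give
$$\log|L_f|\le S+\tfrac12v+\log v$$
outside an event of measure $O(e^{-j_0^2})+o(1)$. Since $S/\sqrt v$ is asymptotically normal, letting $Q\to\infty$ and then $j_0\to\infty$ proves (c).

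For (b), choose a non-zero $\phi\in C_c^\infty((\alpha_1,\alpha_2))$ with $0\le\phi\le1$. The main term in Lemma 9 is at least $5\delta$, for some $\delta>0$ independent of $j_0$ and $q$. Let $\mathcal E\subset\Omega$ be the event that
$$N_{j_0}\ge2\delta,\qquad|N'|\le\delta/2,\qquad|N_\infty|\le\delta/2,\qquad\phi(S/\sqrt v)>0.$$
Consider the expectation in Lemma 9.

- The forms with $N_{j_0}<2\delta$ contribute at most $2\delta+o(1)$.
- Those with $|N'|>\delta/2$ contribute $O_\delta(j_0^32^{-j_0/10})$ in absolute value, by Lemma 8.
- Those with $|N_\infty|>\delta/2$ contribute $o(1)$, by Cauchy–Schwarz and Lemma 8.

Fix $j_0$ large in terms of $\phi$. Then $\mathbb E_q[N_{j_0}1_{\mathcal E}]\ge\delta$ for large $q$, and Cauchy–Schwarz gives
$$\mathbb P_q(\mathcal E)\gg\delta^22^{-j_0}.$$
On $\mathcal E$, the bracket in (18) is at least $\delta$. It is at most $v$ outside a set of measure $o(1)$. On what remains of $\mathcal E$ we have $L_f>0$ and $\mathcal V_f=S/\sqrt v+o(1)\in(\alpha_1,\alpha_2)$. This proves (b). ∎

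## 5. Proof of Theorem 3

(a) Decompose (13) dyadically. The piece at scale $N$ has weight $O(\mathcal L(1+N/Q)^{-2})$, and the pieces with $N>Q^2$ are negligible. So (12) gives $\|L_f\|\ll\mathcal L^{11/2}$.

(b) By (6) and the Hecke relations, any fixed finite collection of the $\lambda_f(n^2)$ converges in law to the model. For $\sigma>1$ the claim follows by absolute convergence.

Let $\frac12<\sigma\le1$ and $X=q^{1/100}$, and put $c_q(n)=\sum_{q\nmid d}d^{-2\sigma}e^{-d^2n/X}$. A contour shift gives
$$L(\sigma,\mathrm{sym}^2f)=\sum_n\frac{c_q(n)\lambda_f(n^2)}{n^\sigma}-\frac1{2\pi i}\int_{(1/2-\sigma)}L(\sigma+w,\mathrm{sym}^2f)\Gamma(w)X^w\,dw.$$
Iwaniec and Michel [IM] prove
$$\mathbb E_q|L(\tfrac12+it,\mathrm{sym}^2f)|^2\ll q^\varepsilon(1+|t|)^{O(1)},$$
so the integral tends to 0 in mean square. By (6), the terms with $n>y$ have mean square $O_\sigma(y^{1-2\sigma})+o(1)$. Also $c_q(n)\to\zeta(2\sigma)$ for fixed $n$.

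Hence $L(\sigma,\mathrm{sym}^2f)$ converges in law to
$$\zeta(2\sigma)\sum_n\lambda(n^2)n^{-\sigma}=\zeta(2\sigma)\prod_pP_p(\sigma-\tfrac12).$$
This is the random Euler product. It is almost surely positive, because $\sum_p\lambda(p^2)p^{-\sigma}$ converges almost surely. ∎

## References

[BF] O. Balkanova, D. Frolenkov, *Non-vanishing of symmetric square L-functions in the weight aspect*, arXiv:2609.09942.

[Bl] V. Blomer, *On the central value of symmetric square L-functions*, Math. Z. 260 (2008).

[BELP] H. Bui, N. Evans, S. Lester, K. Pratt, *Weighted central limit theorems for central values of L-functions*, J. Eur. Math. Soc.

[dF] A. de Faveri, *Optimal large sieve for fixed order characters*, arXiv:2610.04045.

[GR] I. Gradshteyn, I. Ryzhik, *Table of Integrals, Series, and Products*.

[HB] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995).

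[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[ILS] H. Iwaniec, W. Luo, P. Sarnak, *Low lying zeros of families of L-functions*, Publ. Math. IHÉS 91 (2000).

[IM] H. Iwaniec, P. Michel, *The second moment of the symmetric square L-functions*, Ann. Acad. Sci. Fenn. Math. 26 (2001).

[KS] J. Keating, N. Snaith, *Random matrix theory and L-functions at s = 1/2*, Comm. Math. Phys. 214 (2000).

[Kh] R. Khan, *Non-vanishing of the symmetric square L-function at the central point*, Proc. London Math. Soc. 100 (2010).

[LMU] P. Lebacque, K. Matsumoto, Y. Umegaki, *On the value-distribution of the logarithms of symmetric square L-functions in the level aspect*, arXiv:2205.00601.

[LMMU] P. Lebacque, K. Matsumoto, M. Mine, Y. Umegaki, *On the value-distribution of the logarithms of symmetric power L-functions in the level aspect*, arXiv:2209.11918.

[Li] X. Li, *Moments of quadratic twists of modular L-functions*, Invent. Math. 237 (2024).

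[Liu] Z. Liu, *Twisted moment of symmetric square L-functions of level p²*, arXiv:2612.01772.

[OA] OpenAI, *The mean analytic rank of quadratic twists of elliptic curves*, preprint (2026), github.com/openai/math.

[RS] M. Radziwiłł, K. Soundararajan, *Moments and distribution of central L-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015).

[Ro] E. Royer, *Statistique de la variable aléatoire L(sym² f, 1)*, Math. Ann. 321 (2001).

[SY] K. Soundararajan, M. Young, *The second moment of quadratic twists of modular L-functions*, J. Eur. Math. Soc. 12 (2010).

[Za] D. Zagier, *Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields*, Lecture Notes in Math. 627 (1977).
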